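\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ab}{\overline{A}}

\begin{document}

\title{Three-manifold groups in the plane Cremona group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the fundamental group of every compact orientable $3$-manifold acts faithfully on the complex projective plane by birational transformations. The dimension two is optimal. This settles, for orientable manifolds, the birational version of Thurston's question on faithful representations of $3$-manifold groups in a fixed dimension.
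\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

For an algebraically closed field $\KK$, we write $\Cr_n(\KK)$ for the \emph{Cremona group} of birational self-maps of $\PP^n_{\KK}$. The group $\Cr_1(\CC)=\PGL_2(\CC)$ contains the fundamental group of every orientable hyperbolic $3$-manifold. It does not contain the trefoil group, which is non-abelian and has an infinite cyclic center. W. Thurston asked whether all finitely generated $3$-manifold groups embed in $\GL_4(\RR)$ (\cite{Kir97} Problem 3.33), and J. O. Button showed that they do not \cite{But14}. One can still look for a single dimension in which all these groups act faithfully by algebraic transformations. We determine the least such dimension for orientable manifolds and birational transformations.

\paragraph{Some subgroups of the Cremona group.}
Any group of birational self-maps of a rational surface can be viewed in $\Cr_2$. We will use the automorphisms of $\PP^1\times\PP^1$, the affine group $\KK^2\rtimes\GL_2(\KK)$, the monomial group $(\KK^*)^2\rtimes\GL_2(\ZZ)$, and the Jonqui\`eres maps
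\[
(x,y)\mapsto(\gamma(x),\pm y+c(x)),\qquad (x,y)\mapsto(\gamma(x),c(x)y^{\pm1}),
\]
where $\gamma\in\PGL_2(\KK)$ and $c$ is a rational function. The geometric pieces of a $3$-manifold will act by automorphisms of $\PP^1\times\PP^1$ or by Jonqui\`eres maps. Affine and monomial maps will realize the matrices by which the pieces are glued.

\paragraph{Main results.}
All manifolds are connected. They may be non-compact or have a boundary.

\begin{thm}\label{main}
Let $M$ be an orientable $3$-manifold whose fundamental group is finitely generated. Then $\pi_1(M)$ is isomorphic to a subgroup of $\Cr_2(\CC)$.
\end{thm}

\begin{cor}\label{nonor}
Every finitely generated $3$-manifold group has a subgroup of index at most two which embeds in $\Cr_2(\CC)$, and the whole group embeds in $\Cr_4(\CC)$.
\end{cor}

\begin{rmk}
The trefoil group shows that Theorem \ref{main} fails for $\Cr_1(\CC)$. We do not know whether it holds for all non-orientable manifolds. It gives no bound on the dimension of faithful linear representations, since $\Cr_2(\CC)$ has finitely generated subgroups which are not linear \cite{Cor17}.
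\end{rmk}

The essential case is that of a closed prime manifold which carries none of the eight geometries (Theorem \ref{nongeom}). There it is fairly easy to glue actions of the pieces, and the work lies in proving that the result is faithful. To do so we follow a general curve along a path in the Bass--Serre tree and establish convexity inequalities for its degrees and multiplicities.

\paragraph{Previously known results.}
By work of I. Agol, Y. Liu, P. Przytycki and D. Wise, the linearity of $3$-manifold groups was reduced to the case of closed graph manifolds (see \cite{AFW15}). That case was recently settled by D. Wise \cite{Wis26} and by X. Wu and S. Ye \cite{WY26}. Hence every compact $3$-manifold group lies in $\GL_n(\CC)\subset\Cr_n(\CC)$, for some $n$ depending on the manifold. The question of a uniform $n$ is discussed in \cite{WY26}, where dimension $73$ is reached for a finite cover of a non-geometric graph manifold. A uniform bound for Seifert manifolds is proved in \cite{Sei26}, which also reports a preprint stating the bound $1372$ for graph manifolds.

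Embedding in $\Cr_2(\CC)$ is a strong condition. For instance, an infinite Kazhdan subgroup is conjugate into $\PGL_3(\CC)$ (S. Cantat \cite{Can11}), and there are severe restrictions on K\"ahler groups (T. Delzant and P. Py \cite{DP12}) and on Baumslag--Solitar groups (J. Blanc and J. D\'eserti \cite{BD15}). Theorem \ref{main} is immediate for several of the eight geometries. We know of no earlier general result in dimension two for non-geometric manifolds, even up to finite index.

\paragraph{Comparison with other constructions.}
A. Kwon and D. Sullivan \cite{KS19} put geometric structures on non-geometric prime $3$-manifolds by realizing the cusp groups as lattices of translations and matching them by affine maps. Section \ref{affine} uses the same way of matching cusps, in dimension two. Deforming an amalgam by a transcendental element that centralizes the edge group goes back to P. Shalen \cite{Sha79}, and our parameter $t$ plays this role. The two kinds of actions that we use for Seifert pieces are modelled on the centralizers of $(x,y)\mapsto(x,y+1)$ and $(x,y)\mapsto(x,\beta y)$, computed in \cite{BD15}. From $3$-manifold topology we need only the compact core theorem, the prime and JSJ decompositions, and geometrization.

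\section{Free products and geometric manifolds}

An algebraically closed field of characteristic zero with the cardinality of the continuum is isomorphic to $\CC$. So it is enough to produce embeddings in $\Cr_2(\KK)$, where $\KK$ is the algebraic closure of a finitely generated extension of $\CC$.

\subsection{Free products}

The following is a variant of the ping-pong argument of J. Tits \cite{Tit72}.

\begin{lem}\label{free}
The group $\Cr_2(\CC)*\Cr_2(\CC)$ embeds in $\Cr_2(\CC)$.
\end{lem}
\begin{proof}
Let $a$ be a $3\times3$ matrix of indeterminates, let $k$ be the field they generate over $\CC$, and let $p^+,p^0,p^-\in\PP^2(k)$ be the columns of $a$. Let $D^{\pm}$ be the line through $p^0$ and $p^{\pm}$. Put $h=a\operatorname{diag}(t^{-1},1,t)a^{-1}$ and consider the reduction $\PP^2(k(t))\to\PP^2(k)$ at $t=0$. If the reduction of a point $P$ is not on $D^{\mp}$, then $h^{\pm1}(P)$ reduces to $p^{\pm}$.

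Let $g\in\Cr_2(\CC)$ be non-trivial. As $p^{\pm}$ is generic over $\CC$, the map $g$ is defined at $p^{\pm}$ and moves it. As $D^{\pm}$ is a generic line through $p^{\pm}$, we have $g(p^{\pm})\notin D^{\pm}$. Thus $g$ is defined at any point reducing to $p^{\pm}$, and sends it to a point whose reduction is not on $D^{\pm}$.

It follows that a word $g_n(hg'_nh^{-1})g_{n-1}\cdots(hg_1'h^{-1})g_0$, with non-trivial $g_i,g'_i\in\Cr_2(\CC)$, is defined at $p^+$ and sends it off $D^+$. So it is not the identity. Every non-trivial element of the free product is conjugate to a word of this shape.
\end{proof}

\subsection{Cocycles of rational functions}\label{cocycles}

Let $\Gamma\subset\PGL_2(\RR)=\operatorname{Isom}(\mathbb H^2)$ be the group of a compact hyperbolic $2$-orbifold whose singular points are cone points and whose boundary is geodesic or empty. We call the lifts of the boundary to $\mathbb H^2$ the \emph{boundary axes}. Recall that two distinct axes of a discrete group have no common endpoint.

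Fix a homomorphism $\eps:\Gamma\to\{\pm1\}$, and let $\ZZ_\eps$ and $\RR_\eps$ be the corresponding $\Gamma$-modules. Let $\MM\subset\CC(x)^*$ be the group of functions with no zero and no pole at the endpoints of the boundary axes. It is a $\Gamma$-module for $\gamma\cdot f=(f\circ\gamma^{-1})^{\eps(\gamma)}$. Consider an extension
\begin{equation}\label{ext}
1\to\ZZ_\eps=\langle z\rangle\to G\to\Gamma\to1,\qquad g\mapsto\bar g.
\end{equation}
A cocycle $c:G\to\MM$ defines a birational action of $G$ by
\begin{equation}\label{multaction}
g(x,y)=\big(\bar g x,\ c_g(\bar gx)\,y^{\eps(g)}\big).
\end{equation}
This action is faithful if $c_z$ is a real constant greater than $1$.

Fix a torsion-free subgroup $\Gamma_0\subset\ker\eps$ of finite index $N$ in $\Gamma$ which preserves the orientation of $\mathbb H^2$.

\begin{lem}\label{multiplier}
Let $\gamma\in\Gamma_0$ be a hyperbolic element whose axis is not a boundary axis, and let $\ell$ be its translation length.
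\begin{enumerate}
\item If the boundary is empty, then every extension \eqref{ext} has a cocycle $c:G\to\MM$ with $c_z=e^{N\ell}$.
\item If the boundary is a single circle, represented by $p\in\Gamma$, and $\eps(p)=1$, then there is a cocycle $\psi:\Gamma\to\MM$ with $\psi_p=e^{N\ell}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $H^*(\Gamma,\partial;\cdot)$ be the cohomology of $\Gamma$ relative to its boundary subgroups \cite{BE78}. Let $\iota:\ZZ_\eps\to\MM$ be the morphism $n\mapsto e^{n\ell}$. The group $\Gamma_0$ is that of a compact oriented surface. So Poincar\'e--Lefschetz duality identifies $H^2(\Gamma_0,\partial;V)$ with the coinvariants $V_{\Gamma_0}$, naturally in the module $V$.

A homography $u$ with its zero and its pole at the fixed points of $\gamma$ belongs to $\MM$, and $(\gamma\cdot u)/u=e^{\pm\ell}$. Hence $e^\ell$ is trivial in $\MM_{\Gamma_0}$, and $\iota$ induces zero on $H^2(\Gamma_0,\partial;\cdot)$. Restriction followed by transfer is multiplication by $N$. Therefore $\iota^N:n\mapsto e^{nN\ell}$ induces the zero map
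\[
H^2(\Gamma,\partial;\ZZ_\eps)\to H^2(\Gamma,\partial;\MM).
\]
In the first case, the obstruction to extending $\iota^N$ to a cocycle on $G$ is the image of the class of \eqref{ext} under this map. In the second case, the class of $p\mapsto e^{N\ell}$ in $H^1(\langle p\rangle;\MM)$ comes from $H^1(\langle p\rangle;\ZZ)$ by $\iota^N$. So its image in $H^2(\Gamma,\partial;\MM)$ vanishes, and it is the restriction of a class on $\Gamma$. We obtain $\psi$ by correcting a representative with a coboundary.
\end{proof}

\subsection{The eight geometries}

We refer to \cite{Sco83} for the facts used in the next proof.

\begin{prop}\label{geom}
The fundamental group $G$ of a closed orientable geometric $3$-manifold embeds in $\Cr_2(\CC)$.
\end{prop}
\begin{proof}
For $\mathbb H^3$ we have $G\subset\PGL_2(\CC)$. For $S^3$ the group $G$ is isomorphic to a subgroup of $\operatorname{U}(2)$. For $S^2\times\RR$ it is infinite cyclic or infinite dihedral. The isometry group of $\operatorname{Sol}$ is the group of affine maps of $\RR^2$ whose linear part is diagonal or antidiagonal with determinant $\pm1$. All these groups lie in $\Cr_2(\CC)$.

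In the Euclidean case $G\subset\RR^3\rtimes H$, where $H$ is a finite subgroup of $\operatorname{SO}(3)\subset\PGL_2(\CC)$. By the normal basis theorem, $\CC(x)$ contains every finite dimensional complex representation of $H$. So $G$ embeds in the group $\CC(x)\rtimes\PGL_2(\CC)$ of maps $(x,y)\mapsto(\gamma(x),y+c(x))$.

For $\operatorname{Nil}$ we have $G\subset\operatorname{Heis}(\RR)\rtimes H$, where $H\subset\operatorname{O}(2)$ is the point group of the Euclidean base orbifold. This orbifold has no mirrors because the manifold is orientable, so $H$ is cyclic or $(\ZZ/2\ZZ)^2$. Thus $H$ is conjugate in $\GL_2(\CC)$ to a diagonal group, and $G$ embeds in $\operatorname{Heis}(\CC)\rtimes(\CC^*)^2$. This is the triangular subgroup of $\PGL_3(\CC)$.

For $\mathbb H^2\times\RR$ and $\widetilde{\operatorname{SL}}_2$, the group $G$ is an extension \eqref{ext} over a closed hyperbolic orbifold. We conclude by Lemma \ref{multiplier} and Formula \eqref{multaction}.
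\end{proof}

\section{Non-geometric manifolds}

This section is devoted to the following statement, which combines Propositions \ref{additive} and \ref{multiplicative}.

\begin{thm}\label{nongeom}
Let $M$ be a closed orientable prime $3$-manifold which is not geometric. Then $G=\pi_1(M)$ embeds in $\Cr_2(\CC)$.
\end{thm}

\subsection{The tree of pieces}\label{tree}

By geometrization (see \cite{AFW15} Chapter 1), the JSJ decomposition of $M$ is non-trivial. Each piece is a cusped hyperbolic manifold of finite volume, a Seifert manifold over an orbifold of negative Euler characteristic, or the twisted interval bundle over the Klein bottle. Two pieces of the last kind are never adjacent, and no Seifert fibrations of two adjacent pieces match along their common torus.

The twisted interval bundles give vertices of valence two in the Bass--Serre tree. We erase each of them and merge its two edges. We obtain a tree $T$ on which $G$ acts, possibly with inversions. A \emph{flag} is a pair $(v,e)$ where $v$ is an endpoint of the edge $e$. Stabilizers are denoted by $G_v$ and $G_e$. The action has the following properties.
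\begin{itemize}
\item Both flags of an edge $e$ have the same stabilizer $\Lambda_e\cong\ZZ^2$. The group $G_e$ is $\Lambda_e$, or a Klein bottle group if $e$ is inverted. In both cases $G_e$ acts on a real affine plane, with $\Lambda_e$ acting as a lattice of translations.
\item If $v$ is \emph{hyperbolic}, then $G_v$ is a lattice in $\PGL_2(\CC)$. The edges $e$ at $v$ correspond bijectively to its parabolic fixed points $\xi_e$, and $\Lambda_e$ is the stabilizer of $\xi_e$.
\item If $v$ is \emph{Seifert}, then $G_v$ is an extension \eqref{ext} of the group $\Gamma_v$ of the base orbifold by the fiber group $\langle z_v\rangle$. The edges $e$ at $v$ correspond bijectively to the boundary lines of the universal cover of the base. The stabilizer of such a line is $\Lambda_e/\langle z_v\rangle\cong\ZZ$.
\item If $e$ joins two Seifert vertices $v,w$, then $z_v$ and $z_w$ are linearly independent in $\Lambda_e$.
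\end{itemize}
The last property also holds for an inverted edge. Indeed an inversion acts on $\Lambda_e$ by a reflection whose eigenlines are the fibers of the two Seifert fibrations of the twisted interval bundle, and $z_v$ lies on neither.

We call a vertex \emph{terminal} if it is Seifert and its piece has only one boundary torus. Then $G_v$ is transitive on the edges at $v$. Consequently, if two terminal vertices are adjacent, then all vertices are terminal.

\paragraph{Gluing actions.}
Suppose that for one vertex or edge $\sigma$ in each orbit we are given a birational action of $G_\sigma$ on a rational surface $S_\sigma$ over $\KK$. Inducing these actions to $G$, we get a surface $S_\sigma$ for every $\sigma$, and maps $g:S_\sigma\dashrightarrow S_{g\sigma}$ for $g\in G$. Suppose also that for one flag in each orbit we are given a $\Lambda_e$-equivariant birational map $S_e\dashrightarrow S_v$. We transport these maps by $G$ to all flags.

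Composing along paths of $T$ gives \emph{transition maps} $S_\sigma\dashrightarrow S_{\sigma'}$. Since $T$ is a tree, they identify all the function fields with a single field $F$, on which $G$ acts. This defines a homomorphism $G\to\Cr_2(\KK)$ extending the given actions. If $g$ is in its kernel, then $g:S_\sigma\dashrightarrow S_{g\sigma}$ coincides with the transition map, for every $\sigma$.

\subsection{Gluing along affine planes}\label{affine}

In Sections \ref{affine} and \ref{line} we assume that \emph{some vertex is not terminal}. So no two terminal vertices are adjacent. Let $t,\tau$ be indeterminates and let $\KK$ be the algebraic closure of $\CC(t,\tau)$. The words \emph{real} and \emph{complex} mean defined over the subfields $\RR$ and $\CC$ of $\KK$.

For an edge $e$, the surface $S_e$ is the real affine plane of $G_e$ with scalars extended to $\KK$. We denote it by $A_e$. Its space of translations is $\Lambda_e\otimes\KK$. Let $\Ab_e$ be its projective completion and $\Delta_e$ the line at infinity. The maps $g:A_e\to A_{ge}$ are real affine isomorphisms. For a vertex $v$, the surface $S_v$ will be a copy $Q_v$ of $\PP^1\times\PP^1$.

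\subsubsection{Seifert vertices}

Choose a hyperbolic structure of finite area on the interior of the base orbifold. Then $\Gamma_v\subset\PGL_2(\RR)$, and the edges $e$ at $v$ correspond to the parabolic fixed points $\xi_e\in\PP^1(\RR)$. Since $\Gamma_v$ is virtually free, $H^2(\Gamma_v;\RR_\eps)=0$. So there is a cocycle
\begin{equation}\label{b}
b:G_v\to\RR_\eps\quad\text{with}\quad b(z_v)=1.
\end{equation}
If $v$ is terminal, put $b'=0$. Otherwise let $b':\Gamma_v\to\RR_\eps$ be a cocycle which is non-zero on every boundary subgroup. To construct it, take a standard presentation of $\Gamma_v$, in which the product of the boundary generators $p_1,\dots,p_n$ equals a word in the other generators. Let $b'$ vanish on the other generators, and choose non-zero numbers $b'(p_i)$ with sum zero. This is possible because $n\geq2$.

The group $G_v$ acts faithfully on $Q_v$, with coordinates $(x_v,y_v)$, by
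\[
g(x_v,y_v)=\big(\bar gx_v,\ \eps(g)y_v+b(g)+\tau b'(\bar g)\big).
\]
Let $(v,e)$ represent an orbit of flags. Let $X$ be a real homography in $x_v$ with its pole at $\xi_e$. The group $\Lambda_e$ acts on $(X,y_v)$ by the translations $(\chi,b+\tau b')$, where $\chi:\Lambda_e\to\RR$ has kernel $\langle z_v\rangle$. The linear forms $\chi,b$ on $\Lambda_e$ are independent, and $b'$ is a multiple of $\chi$. We choose a real origin in $A_e$ and define $A_e\to Q_v$ by $(X,y_v)=(\chi,b+\tau b')$.

After transport by $G$, every Seifert flag $(v,e)$ has real affine coordinates $(X_{v,e},Y_{v,e})$ on $A_e$ such that $X_{v,e}$ is a real homography in $x_v$ with its pole at $\xi_e$, and
\begin{equation}\label{y}
y_v=Y_{v,e}+\tau R_{v,e}.
\end{equation}
Here $R_{v,e}=0$ if $v$ is terminal. Otherwise $R_{v,e}$ is a non-constant real affine function of $X_{v,e}$.

\subsubsection{Hyperbolic vertices}

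An element $g\in G_v\subset\PGL_2(\CC)$ acts on the first factor of $Q_v$ by $g$ and on the second by its complex conjugate. This action is faithful. For the hyperbolic flags, choose $G$-equivariantly vectors $a_{v,e}\in\Lambda_e\otimes\RR$ such that, if $w$ is the other endpoint of $e$,
\begin{equation}\label{a}
a_{v,e}\neq a_{w,e}\ \text{ if $w$ is hyperbolic},\qquad a_{v,e}\notin\RR z_w\ \text{ if $w$ is Seifert}.
\end{equation}
A general choice works, since an inversion acts non-trivially on $\Lambda_e$.

Let $(v,e)$ represent an orbit of flags. Let $U$ be a complex homography in the first coordinate with its pole at $\xi_e$, and let $U'$ be the conjugate homography in the second coordinate. The group $\Lambda_e$ acts on $(U,U')$ by the translations $(\chi,\bar\chi)$, where $\chi$ maps $\Lambda_e$ isomorphically onto a lattice of $\CC$. Extend $\chi$ and $\bar\chi$ to $\KK$-linear forms. We choose a real origin $o\in A_e$ and define $A_e\to Q_v$ by
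\begin{equation}\label{U}
U(P)=\chi(P-o-ta_{v,e}),\qquad U'(P)=\bar\chi(P-o-ta_{v,e}).
\end{equation}
After transport by $G$, every hyperbolic flag has coordinates $(U_{v,e},U'_{v,e})$ of this form.

We have now defined a homomorphism $G\to\Cr_2(\KK)$.

\subsubsection{Corners and marked points}

For every flag $(v,e)$, the plane $A_e$ is the complement in $Q_v$ of the two rulings through a point $q_{v,e}$, which we call the \emph{corner}. It is $(\xi_e,\infty)$ if $v$ is Seifert and $(\xi_e,\bar\xi_e)$ if $v$ is hyperbolic. The map $Q_v\dashrightarrow\Ab_e$ blows up the corner, with exceptional curve $\Delta_e$, and contracts the two rulings to two distinct points of $\Delta_e$. These are the \emph{marked points} of the flag.

If $v$ is hyperbolic, the marked points are the kernels of $\chi$ and $\bar\chi$. They are complex conjugate and not real. If $v$ is Seifert, one of them is the direction $\zeta_{v,e}$ of $z_v$. It is real, it is the image of the ruling $\{y_v=\infty\}$, and the lines through it are the level sets of $x_v$. The other one is the direction $\kappa_{v,e}$ of the level sets of $y_v$. By \eqref{y}, it is real if $v$ is terminal. Otherwise it is defined over $\CC(\tau)$ but not over $\CC$, and it specializes to $\zeta_{v,e}$ at $\tau=\infty$.

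An edge is \emph{transverse} if its four marked points are distinct. Recall that $\zeta_{v,e}\neq\zeta_{w,e}$ if $e$ joins two Seifert vertices $v,w$, and that these vertices are not both terminal. So the description above gives:

\begin{lem}\label{edges}
An edge $e$ which is not transverse is of one of two kinds.
\begin{enumerate}
\item A \emph{conformal edge}: both endpoints are hyperbolic and have the same pair of marked points.
\item A \emph{flip}: one endpoint $u$ is terminal, the other one $w$ is Seifert and not terminal, and $\kappa_{u,e}=\zeta_{w,e}$. Then all the edges at $u$ are flips.
\end{enumerate}
\end{lem}

\subsection{Following a general line}\label{line}

Fix a path $e_0,v_1,e_1,\dots,v_n,e_n$ in $T$ without backtracking, with $n\geq1$, such that $v_1$ and $v_n$ are not terminal. Our aim is to show that the transition map $\Ab_{e_0}\dashrightarrow\Ab_{e_n}$ is not an isomorphism.

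Cut the sequence $v_1,\dots,v_n$ at those edges among $e_1,\dots,e_{n-1}$ which are transverse. By Lemma \ref{edges}, each of the resulting \emph{segments} has one of three types:
\begin{itemize}
\item[(A)] a single Seifert vertex;
\item[(B)] one or more hyperbolic vertices, joined by conformal edges;
\item[(C)] a sequence $w_0,u_1,w_1,\dots,u_j,w_j$ of Seifert vertices joined by flips, where $j\geq1$, the $u_i$ are terminal and the $w_i$ are not.
\end{itemize}
A segment $\Sigma$ has two \emph{outer edges}, namely the edges of the path just before and just after it. Each outer edge forms a flag with a vertex of $\Sigma$, so we can speak of the corner and of the marked points of $\Sigma$ at this edge.

\subsubsection{Chains of hyperbolic vertices}

An element of $\PP^1(\CC(t))$ is \emph{bounded} if its value at $t=\infty$ is finite. We write $O(1)$ for a point whose real affine coordinates are bounded.

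\begin{lem}\label{chain}
Let $\Sigma$ be a segment of type (B) with outer edges $e,e'$, and let $v\in\Sigma$ be the endpoint of $e$. The transition maps between the quadrics of $\Sigma$ are isomorphisms. The corner of $\Sigma$ at $e'$ lies in $A_e\subset Q_v$, and has the form $ta_{v,e}+O(1)$.
\end{lem}
\begin{proof}
Along a conformal edge, each of the coordinates $U,U'$ on one side is an affine function over $\CC(t)$ of one of the coordinates on the other side. This proves the first assertion.

Let $(u,f)$ be a hyperbolic flag, and let $P\in Q_u(\CC(t))$ be a point where $U_{u,f}$ and $U'_{u,f}$ are both unbounded. Let $f'\neq f$ be another edge at $u$. The coordinates $U_{u,f'},U'_{u,f'}$ are complex homographies in $U_{u,f},U'_{u,f}$ which do not fix $\infty$. So they are bounded at $P$. By \eqref{U}, the point $P$ lies in $A_{f'}$ and equals $ta_{u,f'}+O(1)$. If the other endpoint $u'$ of $f'$ is hyperbolic, then $U_{u',f'}$ and $U'_{u',f'}$ are both unbounded at $P$. This follows from \eqref{a}, because $\chi$ and $\bar\chi$ vanish on no non-zero real vector.

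Both coordinates at $e'$ are infinite at the corner. We conclude by induction along $\Sigma$, from $e'$ to $e$.
\end{proof}

For an outer edge $e$ of a segment $\Sigma$, with endpoint $v\in\Sigma$, define a point $s(\Sigma,e)\in\Ab_e$ as follows. In types (A) and (C) it is $\zeta_{v,e}$. In type (B) it is the corner of $\Sigma$ at the other outer edge.

If $e$ separates $\Sigma$ from another segment $\Sigma'$, put $r(\Sigma,e)=s(\Sigma',e)$. If $e$ is $e_0$ or $e_n$, let $r(\Sigma,e)$ be any real point of $\Delta_e$ other than $s(\Sigma,e)$. Lemma \ref{chain} and \eqref{a} imply:
\begin{itemize}
\item[(i)] $r(\Sigma,e)\neq s(\Sigma,e)$;
\item[(ii)] if $v$ is Seifert, then $r=r(\Sigma,e)$ is either a real point of $\Delta_e$, or a point of $A_e(\CC(t))$ with $X_{v,e}(r)\notin\CC$.
\end{itemize}

\subsubsection{Chains of flips}

Fix a smooth projective surface which dominates all the planes and quadrics of the path. Intersection numbers are computed on this surface. The \emph{class} of a pencil is the class of the strict transform of a general member. For a pencil of lines in one of our planes, we also blow up the base point, so that this class is nef and has square zero.

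\begin{lem}\label{flips}
Let $\Sigma$ be a segment of type (C) with outer edges $e,e'$. The pencils of lines through $s(\Sigma,e)$ and through $s(\Sigma,e')$ have the same class $\Xi$. The classes $\Phi,\Phi'$ of the pencils of lines through $r(\Sigma,e)$ and $r(\Sigma,e')$ satisfy
\[
\Xi\cdot\Phi=\Xi\cdot\Phi'=1,\qquad \Phi\cdot\Phi'\geq4.
\]
\end{lem}
\begin{proof}
Along a flip $f$ between $u_i$ and $w$, the function $y_{u_i}$ is a real affine function of $X_{w,f}$. Hence every $x_{w_i}$ is a real homography in $x:=x_{w_0}$. This proves the first assertion. The two equalities follow from (i).

We attach a function $\phi_f\in F$ to each edge $f$ of the path having an endpoint $w$ among the $w_i$. If $f$ joins $w$ to one of the $u_i$, put $\phi_f=X_{u_i,f}$. Suppose that $f$ is an outer edge, and let $r=r(\Sigma,f)$. If $r\in\Delta_f$, let $\phi_f$ be a real affine function whose level lines pass through $r$. Otherwise put
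\[
\phi_f=\frac{Y_{w,f}-Y_{w,f}(r)}{X_{w,f}-X_{w,f}(r)}.
\]
Thus $\phi_e$ and $\phi_{e'}$ define the pencils $\Phi$ and $\Phi'$. In all cases $Y_{w,f}-P_f\phi_f\in\CC(t,x)$, where $P_f$ is either a non-zero real constant or $X_{w,f}-X_{w,f}(r)$.

Let $f,f'$ be the edges before and after $w_i$. Compare the two expressions \eqref{y} of $y_{w_i}$. We see that $\phi_{f'}$ is the image of $\phi_f$ under the homography with matrix
\[
W_i=\begin{pmatrix}P_f&\tau\rho_i+\beta_i\\0&P_{f'}\end{pmatrix},\qquad \rho_i=R_{w_i,f}-R_{w_i,f'},\quad \beta_i\in\CC(t,x).
\]
Since $w_i$ is not terminal, $\rho_i\in\RR(x)$ has exactly two poles, at $\xi_f$ and $\xi_{f'}$, and they are simple. At $u_i$, the two functions $\phi_f$ are related by a real homography which does not fix $\infty$. So its matrix $N_i$ has a non-zero lower left entry $\nu_i$. Altogether $\phi_{e'}$ is the image of $\phi_e$ under
\[
B=W_j\,(N_jW_{j-1}\cdots W_1N_1)\,W_0.
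\]

The number $\Phi\cdot\Phi'$ is the degree in $x$ of $(B_{11}c+B_{12})/(B_{21}c+B_{22})$ for a general $c\in\KK$. This is the degree of the map
\begin{equation}\label{P3}
\PP^1\to\PP^3,\qquad x\mapsto[B_{11}:B_{12}:B_{21}:B_{22}].
\end{equation}
Indeed, rescale $B$ so that its entries are forms without a common zero. A common zero of the numerator and the denominator is then a zero of $\det B$, and each such zero excludes at most one value of $c$.

The entries of the product in parentheses are polynomials in $\tau$ of degree at most $j-1$. In its lower left entry, the coefficient of $\tau^{j-1}$ is $\omega=\nu_1\cdots\nu_j\,\rho_1\cdots\rho_{j-1}\neq0$. Hence the leading terms in $\tau$ of the entries of $B$ are
\[
\omega\begin{pmatrix}\tau^{j}\rho_jP_e&\tau^{j+1}\rho_j\rho_0\\ \tau^{j-1}P_{e'}P_e&\tau^{j}P_{e'}\rho_0\end{pmatrix}.
\]
Dividing each coordinate of \eqref{P3} by its own power of $\tau$ does not change the degree. Specializing afterwards at $\tau=\infty$ cannot increase it. Therefore
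\[
\Phi\cdot\Phi'\geq\deg\,[\rho_jP_e:\rho_j\rho_0:P_{e'}P_e:P_{e'}\rho_0]=\deg(\rho_0/P_e)+\deg(\rho_j/P_{e'}).
\]
If $P_e$ is constant, then $\deg(\rho_0/P_e)=2$. Otherwise, division by $P_e$ removes the pole of $\rho_0$ at $\xi_e$ and keeps the other one. It also creates a new pole, because by (ii) the zero of $P_e$ is not a complex point, while the zeros and poles of $\rho_0$ are. So the degree is again $2$. The same holds for $\rho_j/P_{e'}$.
\end{proof}

\subsubsection{Two inequalities}

Let $C$ be a general line in $\Ab_{e_0}$. We use the same letter for its strict transforms. They differ from any finite list of curves given in advance, so B\'ezout's inequality applies to the lines and rulings below. In a plane $\Ab_e$, write $d$ for the degree of $C$ and $m(P)$ for its multiplicity at $P$.

Let $e$ be an outer edge of a segment $\Sigma$, and let $p,p'$ be the marked points of $\Sigma$ at $e$. Put
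\[
\mu(\Sigma,e)=\begin{cases}d-m(p)-m(p')&\text{in types (A) and (B)},\\ m(r(\Sigma,e))&\text{in type (C)},\end{cases}
\qquad
\delta(\Sigma,e)=\mu(\Sigma,e)-m(s(\Sigma,e)).
\]
In types (A) and (B), the number $\mu(\Sigma,e)$ is the multiplicity of $C$ at the corner of the quadric. In particular $\mu\geq0$ in all cases.

\begin{lem}\label{junction}
If the edge $e$ separates two segments $\Sigma,\Sigma'$, then $\delta(\Sigma,e)+\delta(\Sigma',e)\geq0$.
\end{lem}
\begin{proof}
Write $\mu,s$ and $\mu',s'$ for the data of the two segments at $e$. We need $\mu+\mu'\geq m(s)+m(s')$. The edge $e$ is transverse, so the multiplicities at its four marked points add up to at most $d$.

If neither segment has type (C), this gives $\mu+\mu'\geq d$. Moreover $d\geq m(s)+m(s')$, because $s\neq s'$ by (i). If only $\Sigma$ has type (C), then $\mu=m(s')$, and $\mu'\geq m(s)$ because $s$ is a marked point of $\Sigma$. If both have type (C), there is equality.
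\end{proof}

\begin{lem}\label{crossing}
If $e,e'$ are the outer edges of a segment $\Sigma$, then $\delta(\Sigma,e)+\delta(\Sigma,e')\leq0$.
\end{lem}
\begin{proof}
Write $\mu,s,\delta$ and $\mu',s',\delta'$ for the data of $\Sigma$ at $e$ and at $e'$.

\emph{Type (A).} The two corners are distinct points of the ruling $D=\{y_v=\infty\}$. Let $k$ be the intersection number of $C$ and $D$ in $Q_v$, so that $\mu+\mu'\leq k$. The point $s$ is obtained by contracting $D$ after blowing up the corner at $e$. Hence $m(s)=k-\mu$, and likewise $m(s')=k-\mu'$. We get $\delta+\delta'=2(\mu+\mu'-k)\leq0$.

\emph{Type (B).} By Lemma \ref{chain} we have $m(s)=\mu'$ and $m(s')=\mu$. So $\delta+\delta'=0$.

\emph{Type (C).} The class of the pencil of lines through a point $P$ has intersection number $d-m(P)$ with $C$. In the notation of Lemma \ref{flips}, this gives
\begin{equation}\label{deltaC}
\delta=C\cdot(\Xi-\Phi),\qquad\delta'=C\cdot(\Xi-\Phi').
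\end{equation}
The class $\Theta=\Phi+\Phi'-2\Xi$ satisfies $\Theta^2=2\,\Phi\cdot\Phi'-8\geq0$ and $\Theta\cdot\Xi=2$. By the Hodge index theorem, it lies in the closed positive cone. So does the nef class $C$. Hence $\delta+\delta'=-C\cdot\Theta\leq0$.
\end{proof}

\begin{prop}\label{additive}
If some vertex is not terminal, then the homomorphism $G\to\Cr_2(\KK)$ of Section \ref{affine} is injective.
\end{prop}
\begin{proof}
Let $\Sigma$ be the first segment of our path, with outer edges $e_0$ and $e'$. We claim that $\delta(\Sigma,e')<0$. In types (A) and (B) we have $\delta(\Sigma,e_0)=1$, since $C$ is a general line, and the claim follows from Lemma \ref{crossing}. In type (C) we have $C\cdot\Xi=1$. The class $C-\Phi$ is effective and $\Phi'$ is nef, so $C\cdot\Phi'\geq\Phi\cdot\Phi'\geq4$. The claim follows from \eqref{deltaC}.

Apply Lemmas \ref{junction} and \ref{crossing} alternately. On each later segment, $\delta$ is positive at the first outer edge and negative at the second. For the last segment $\Sigma$ we obtain $m(s(\Sigma,e_n))>\mu(\Sigma,e_n)\geq0$. So the image of a general line passes through a fixed point of $\Ab_{e_n}$. The transition map $\Ab_{e_0}\dashrightarrow\Ab_{e_n}$ is therefore not an isomorphism.

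Suppose now that $g\neq1$ is in the kernel, and let $v$ be a vertex which is not terminal. As $G_v$ acts faithfully, $gv\neq v$. There are infinitely many edges at $v$, so we can choose one, $e$, such that neither $e$ nor $ge$ lies between $v$ and $gv$. The above applies to the path $e,v,\dots,gv,ge$. But its transition map is the isomorphism $g:\Ab_e\to\Ab_{ge}$, a contradiction.
\end{proof}

\subsection{Gluing along an algebraic torus}

We now assume that \emph{all vertices are terminal}. The previous construction can fail here: if the two pairs of marked points of an edge coincide, then the whole group acts by automorphisms of a single quadric. So we let the fibers act by multiplications, and we open the cusps of the base orbifolds into geodesic boundaries. We work over $\CC$.

\begin{prop}\label{multiplicative}
If all vertices are terminal, then $G$ embeds in $\Cr_2(\CC)$.
\end{prop}
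\begin{proof}
There is a single orbit of edges. Fix an edge $e$ with endpoints $v,w$, and write $\Lambda=\Lambda_e$. Either $v$ and $w$ are in different orbits, or $e$ is inverted. In the first case, everything we do for $v$ is also done for $w$, with the roles exchanged. In the second case, the data of $w$ are obtained from those of $v$ by an inversion.

\emph{The edge.} Complete $z_v$ to a basis $(p_v,z_v)$ of $\Lambda$, with dual basis $(\chi_v,\eta_v)$. The forms $\chi_v$ and $\chi_w$ are independent. Let $L_v,L_w$ be positive numbers, to be chosen later, with $L_v=L_w$ if $e$ is inverted. Define an automorphism $\varphi$ of $\Lambda\otimes\RR$ by
\[
\chi_v\circ\varphi=L_v\chi_v,\qquad\chi_w\circ\varphi=L_w\chi_w.
\]
Note that $\varphi(z_v)=L_wz_v$. Let $S_e$ be the torus $\Lambda\otimes\CC^*$, on which $p\in\Lambda$ acts by the translation $\exp\varphi(p)$. If $e$ is inverted, then $\varphi$ is scalar and the action extends to $G_e$: an element acting on $\Lambda\otimes\RR$ by $P\mapsto BP+c$ acts on $S_e$ by $P\mapsto\exp(L_vc)B(P)$.

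Let $X,Y$ be the characters of $S_e$ defined by $\chi_v,\eta_v$. For an integer $k$, put $Y'=X^kY$. In the coordinates $(X,Y')$ we have
\begin{equation}\label{torus}
z_v(X,Y')=(X,e^{L_w}Y'),\qquad p_v(X,Y')=\big(e^{L_v}X,\ e^{\eta_v(\varphi(p_v))+kL_v}\,Y'\big).
\end{equation}

\emph{The parameters.} Fenchel--Nielsen coordinates (see \cite{Thu80} Chapter 13) give a continuous family of hyperbolic structures on the base orbifold of $v$, indexed by the length $L\in[0,1]$ of the geodesic boundary, where $L=0$ means a cusp. Take $\Gamma_0\subset\Gamma_v$ and $N$ as in Section \ref{cocycles}, and an element $\gamma\in\Gamma_0$ which is hyperbolic for $L=0$. For $L>0$ its axis is not a boundary axis. Its translation length $\ell(L)$ is continuous and positive on $[0,1]$.

Choose an integer $k_0>N\ell(1)$ and put $\lambda_v(L)=N\ell(L)-k_0L$. There is an $L_0\in(0,1)$ such that $\lambda_v$ and $\lambda_w$ are both positive at $L_0$. Both are negative at $1$. With $b$ as in \eqref{b}, put
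\[
E_v=\eta_v(\varphi(p_v))-L_wb(p_v).
\]
This is a linear function of $(L_v,L_w)$. For every large integer $j$, the function $j\lambda_v(L_v)-E_v$ is positive on the side $L_v=L_0$ of the square $[L_0,1]^2$, and negative on the side $L_v=1$. The same holds for $w$. By the Poincar\'e--Miranda theorem, we can choose $(L_v,L_w)$ in the square with
\begin{equation}\label{miranda}
E_v=j\lambda_v(L_v),\qquad E_w=j\lambda_w(L_w).
\end{equation}
If $e$ is inverted, there is one equation in one unknown, and we use the intermediate value theorem. Put $k=jk_0$.

\emph{The vertices.} Embed $\Gamma_v$ in $\PGL_2(\RR)$ by the structure with boundary length $L_v$, in such a way that $p_v$ acts by $X\mapsto e^{L_v}X$. Let $\psi$ be the cocycle given by the second part of Lemma \ref{multiplier}. The cocycle $c=\exp(L_wb)\,\psi^j$ on $G_v$ satisfies $c_{z_v}=e^{L_w}$. By \eqref{miranda},
\[
c_{p_v}=\exp\big(L_wb(p_v)+jN\ell(L_v)\big)=\exp\big(\eta_v(\varphi(p_v))+kL_v\big).
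\]
So Formula \eqref{multaction}, in the coordinates $(X,Y')$, defines a faithful action of $G_v$ which extends \eqref{torus}. Gluing as in Section \ref{tree}, we get an action of $G$ on a field $F\cong\CC(X,Y)$. Each vertex $u$ has a base coordinate $x_u\in F$, defined up to a homography, with $x_v=X$. An element $g$ sends $\CC(x_u)$ to $\CC(x_{gu})$.

\emph{Faithfulness.} We can take for $x_w$ the character defined by $\chi_w$. Then
\[
x_w=X^{\alpha}Y'^{\beta},\qquad\beta=\chi_w(z_v)\neq0,\quad\alpha=\chi_w(p_v)-k\beta.
\]
We take $j$ large enough to have $\alpha\neq0$, and likewise with $v$ and $w$ exchanged. Let $g\in G_v\setminus\Lambda$. The function $x_w\circ g^{-1}$ is a base coordinate of $gw$, and \eqref{multaction} gives
\begin{equation}\label{ratio}
(x_w\circ g^{-1})\,x_w^{-\eps(g)}=(X\circ\bar g^{-1})^{\alpha}\,X^{-\eps(g)\alpha}\,f(X)\qquad\text{with } f\in\MM.
\end{equation}
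The zeros and poles of $X$ and $X\circ\bar g^{-1}$ are the four endpoints of two distinct boundary axes, and $f$ has no zero or pole there. Hence the right hand side of \eqref{ratio} is a rational function of $X$ of degree at least $2$.

Let $u_0,\dots,u_n$ be a path in $T$ without backtracking, with $n\geq1$, and let $C$ be a general level curve of $x_{u_0}$. Let $h_i$ be the degree of the restriction of $x_{u_i}$ to $C$. It does not depend on the choice of the base coordinate. The degree of a product or quotient of two functions on $C$ is at most the sum of their degrees. So \eqref{ratio}, transported by $G$, yields
\[
h_{i-1}+h_{i+1}\geq2h_i\qquad(0<i<n).
\]
We have $h_0=0$. We have $h_1>0$ because $x_{u_0}$ and $x_{u_1}$ are algebraically independent. By convexity $h_n>0$, so that $\CC(x_{u_n})\neq\CC(x_{u_0})$.

Thus distinct vertices have distinct subfields $\CC(x_u)$. An element acting trivially on $F$ must fix $v$, and it is trivial because $G_v$ acts faithfully.
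\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
By P. Scott's core theorem \cite{Sco73}, $M$ contains a compact $3$-dimensional submanifold with the same fundamental group. So we may assume that $M$ is compact. If it has a boundary, then it is a retract of its double, and its group embeds in that of the double. So we may assume that $M$ is closed. Then $\pi_1(M)$ is the free product of the groups of finitely many closed orientable prime manifolds. Each factor embeds in $\Cr_2(\CC)$, by Proposition \ref{geom} or Theorem \ref{nongeom}. The free product embeds by Lemma \ref{free}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nonor}]
We only need to consider a non-orientable manifold $M$. The group $H$ of its orientation cover has index two in $\pi_1(M)$, so it is finitely generated, and it embeds in $\Cr_2(\CC)$ by Theorem \ref{main}. The group $\pi_1(M)$ embeds in the wreath product $(H\times H)\rtimes\ZZ/2\ZZ$. The latter acts faithfully by birational transformations on the rational variety $\PP^2\times\PP^2$.
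\end{proof}

\end{document}
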